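\documentclass{amsart}
\usepackage{amsthm,amsmath,amssymb}
\numberwithin{equation}{section}
\theoremstyle{plain}
\newtheorem{thm}{Theorem}[section]
\newtheorem{prop}[thm]{Proposition}
\newtheorem{lem}[thm]{Lemma}
\newtheorem{cor}[thm]{Corollary}
\theoremstyle{definition}
\newtheorem{defn}[thm]{Definition}
\newtheorem{example}[thm]{Example}
\theoremstyle{remark}
\newtheorem{rem}[thm]{Remark}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Fil}{Fil}
\DeclareMathOperator{\Lie}{Lie}
\DeclareMathOperator{\Der}{Der}
\DeclareMathOperator{\Ad}{Ad}
\DeclareMathOperator{\res}{res}
\newcommand{\Q}{\mathbb{Q}}
\newcommand{\Z}{\mathbb{Z}}
\newcommand{\bB}{\mathbb{B}}
\newcommand{\bE}{\mathbb{E}}
\newcommand{\bL}{\mathbb{L}}
\newcommand{\bM}{\mathbb{M}}
\newcommand{\bP}{\mathbb{P}}
\newcommand{\bS}{\mathbb{S}}
\newcommand{\bV}{\mathbb{V}}
\newcommand{\bW}{\mathbb{W}}
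\newcommand{\cF}{\mathcal{F}}
\newcommand{\cK}{\mathcal{K}}
\newcommand{\cO}{\mathcal{O}}
\newcommand{\cP}{\mathcal{P}}
\newcommand{\fa}{\mathfrak{a}}
\newcommand{\fh}{\mathfrak{h}}
\newcommand{\fn}{\mathfrak{n}}
\newcommand{\fo}{\mathfrak{o}}
\newcommand{\kb}{{\overline{k}}}
\newcommand{\dR}{\mathrm{dR}}
\newcommand{\pst}{\mathrm{pst}}
\newcommand{\OB}{\mathcal{O}\mathbb{B}}

\begin{document}
\title{A local Galois criterion for geometric origin of a $p$-adic local system}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
Call a $p$-adic Galois representation of a $p$-adic field motivic if it is potentially a direct summand of a sum of Tate twists of cohomology groups of smooth projective varieties. We prove that a geometrically semisimple $p$-adic local system on a smooth variety over a $p$-adic field comes, in the same sense, from smooth projective families if and only if its intersection cohomology groups are motivic on all projective varieties mapping rationally to a fixed dense open subset of the base. Nothing is assumed about the rank, the Hodge-Tate weights, or the varieties that realize these groups. If the monodromy group is adjoint and has no factor of Shimura type, it is enough that a set of stalks of positive measure, over a sufficiently ramified field, be motivic. As a consequence, whether an absolutely geometrically irreducible de Rham local system over a number field is of geometric origin is decided by a single local Galois representation.
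\end{abstract}
\maketitle

\section{Introduction}

Fontaine and Mazur \cite{FM} proposed a characterization of the $p$-adic Galois representations of a number field that come from algebraic varieties. Liu and Zhu extended the conjecture to local systems \cite[Remark 1.1]{LZ}, after discovering that a local system with one de Rham stalk is de Rham everywhere. Many properties of local systems of geometric origin have since been proved without any family of varieties at hand. Shimizu showed that generalized Hodge-Tate weights are constant \cite{Sh18}. Petrov showed that geometrically irreducible local systems are de Rham up to a twist \cite{Pet}. Relative $p$-adic monodromy theorems were obtained by Shimizu, by Diao, Moon and Yao, and by Du \cite{Sh22,DMY,Du}.

Much less is known about producing the family itself. Snowden and Tsimerman \cite{ST} and Krishnamoorthy, Yang and Zuo \cite{KYZ} do so for certain local systems of rank two, starting from Drinfeld's abelian schemes in positive characteristic. In this paper we show, in every rank and for all weights, that the existence of the family is a property of Galois representations of $p$-adic fields.

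Let $k$ be a finite extension of $\Q_p$, let $X$ be a smooth geometrically connected variety over $k$, and let $\bL$ be a $\Q_p$-local system on $X$. We call $\bL$ \emph{motivic} if, after a finite extension of $k$, its restriction to some dense open $U\subset X$ is a direct summand of a finite sum of local systems $R^if_\ast\Q_p(j)$ with $f\colon Y\to U$ smooth and projective. When $X$ is a point, this defines motivic Galois representations. Our main result is the following.

\begin{thm}[Theorem~\ref{thm:main}]\label{intro:main}
Assume that $\bL$ is geometrically semisimple. The following conditions are equivalent:
\begin{enumerate}
\item $\bL$ is motivic.
\item There is a dense open $U\subset X$ such that the Galois representation $IH^i(Z,\bL)$ is motivic for every $i$ and every irreducible projective variety $Z$ over $\kb$ with a rational map to $U$.
\end{enumerate}
\end{thm}

If $X$ is projective, it suffices in (2) to consider the ordinary cohomology groups $H^i(Z,\bL)$ of smooth projective varieties $Z\to X$ whose image meets $U$. The content of the theorem is that (2) implies (1). Condition (2) imposes no relation among the varieties that realize the different groups, and no bound on their dimensions or degrees. The summands are not required to be cut out by algebraic cycles.

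Stalks alone do not suffice in general (Example~\ref{ex:Mumford}). They do suffice when the Hodge-Tate weights of the monodromy algebra are larger than those found on Shimura varieties. Let $H$ be the Zariski closure of the geometric monodromy group of $\bL$. Its Lie algebra $\fh$ is a sub-local system of $\End(\bL)$.

\begin{thm}[Theorem~\ref{thm:stalks}]\label{intro:stalks}
Assume that $H^\circ$ is semisimple and adjoint, and that no nonzero ideal of $\fh$ has all its Hodge-Tate weights in $\{-1,0,1\}$. Let $k'/k$ be a finite extension of ramification index at least $(\operatorname{rank}\bL)^2$. Then either $\bL$ is motivic, or the set of $x\in X(k')$ with $\bL_x$ motivic has measure zero.
\end{thm}

Both results come from a bound on Hodge-Tate weights. There is a normal subgroup $N\subset H$ such that a representation of $H$ is of geometric origin exactly when $N$ acts trivially on it. We put $\fo(\bL):=[\fh,\Lie N]$.

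\begin{thm}[Theorem~\ref{thm:key}]\label{intro:key}
Let $\bL$ be arbitrary and let $k'$ be as above. If the set of $x\in X(k')$ with $\bL_x$ motivic does not have measure zero, then all Hodge-Tate weights of $\fo(\bL)$ are at most $1$.
\end{thm}

Let us describe the proofs. There are only countably many families of varieties over $\Q$. So in Theorem~\ref{intro:key}, on some ball in $X(k')$, the stalk $\bL_x$ is a summand of a stalk $\bM_y$ of one motivic local system $\bM$. In suitable horizontal bases the inclusion and the retraction are matrices over the maximal unramified extension of $\Q_p$, so the same two matrices serve for all inertial conjugates of $(x,y)$. An argument of Ax-Schanuel type lets us move the basis of one conjugate of $\bL$ in any direction of $\fo(\bL)$ while all the other bases stay horizontal. Griffiths transversality then forces that direction to lie in $\Fil^{-1}$. We have no control over the rank of $\bM$, which is chosen after $k'$. The retraction moves the computation into $\End(\bL)$, and this is why the required ramification depends only on $\bL$.

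For Theorem~\ref{intro:main}, we construct from $\bL$ an extension $\bE$ of local systems such that $\fo(\bE)$ has a weight at least $2$ whenever $\bL$ is not of geometric origin. We then find $\bE$ in a degeneration of intersection cohomology groups of $\bL$.

Several ideas here come from earlier work. Lawrence and Venkatesh \cite{LV} pass to points of large degree in order to make a $p$-adic period map large compared with its Frobenius symmetries. Baldi, Klingler and Ullmo \cite{BKU} use Griffiths transversality to show that intersections with period images are atypical in high level. Proposition~\ref{prop:Ax} adapts the proof of the Ax-Schanuel theorem for connections by Bl\'azquez-Sanz, Casale, Freitag and Nagloo \cite{BCFN}, which goes back to Ax \cite{Ax}.

Finally, we mention the consequence for number fields. If $\bL$ is defined over a number field, is absolutely geometrically irreducible, and is de Rham at a place above $p$, then it is of geometric origin if and only if one sufficiently general member of an explicit family of local Galois representations is motivic (Corollary~\ref{cor:global}). We do not prove the conjecture of Liu and Zhu, and we do not deduce it from the conjecture of Fontaine and Mazur. The latter concerns the members of that family at algebraic points, and these points have measure zero.

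The paper is organized as follows. Section~\ref{sec:origin} defines $\fo(\bL)$. Section~\ref{sec:RH} relates the monodromy algebra of a de Rham local system to its connection. Sections~\ref{sec:stalks} and~\ref{sec:criterion} prove Theorems~\ref{intro:key} and~\ref{intro:main}. Section~\ref{sec:applications} contains the applications.

\medskip
\noindent{\bf Conventions.}
A local system is a continuous representation of the \'etale fundamental group on a finite-dimensional $\Q_p$-vector space. Cohomology is taken over an algebraic closure. Objects over $\kb$ are tacitly descended to a finite extension of $k$, and Galois actions are those of a sufficiently small open subgroup. The \emph{weights} of a local system are the generalized Hodge-Tate weights of any classical stalk; they do not depend on the stalk by \cite[Theorem 1.1]{Sh18}. The weight of $\Q_p(1)$ is $1$.

\section{Local systems of geometric origin}\label{sec:origin}

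\subsection{Set-up}

A local system on $X_\kb$ is \emph{of geometric origin} if each of its composition factors is, on a dense open subset, a direct summand of some $R^if_\ast\Q_p$ with $f$ smooth and projective. We apply this term to a local system on $X$ by restricting it to $X_\kb$. By Deligne's semisimplicity theorem, the K\"unneth formula and Poincar\'e duality, this class is stable under subquotients, extensions, tensor products and duals. It contains the local systems with finite monodromy and is stable under finite \'etale direct images.

We will use nearby cycles in the following form. Let $T$ be smooth and geometrically connected over $k$, with function field $\kappa$. Let $B\subset T\times\mathbb{G}_m$ be a dense open subset, and let $t$ be the coordinate on $\mathbb{G}_m$. The field $\bigcup_n\kappa((t^{1/n}))$ contains $k(B)$ and has the same absolute Galois group as $\kappa$. Restricting a local system $\bV$ on $B$ to this field gives, by Abhyankar's lemma, a local system $\psi\bV$ on a dense open subset of $T$. The functor $\psi$ is an exact tensor functor. It is defined in the same way over $\kb$.

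\begin{lem}\label{lem:origin}\hfill
\begin{enumerate}
\item Let $g\colon Z\to X$ be a dominant morphism of smooth geometrically connected varieties. A local system on $X_\kb$ is of geometric origin if and only if its pullback by $g$ is.
\item The functor $\psi$ preserves geometric origin.
\end{enumerate}
\end{lem}

\begin{proof}
One direction of (1) is clear. For the other, shrink $Z$ so that the relevant families are smooth and projective over it. Choose a locally closed $Z'\subset Z_\kb$ such that $g'\colon Z'\to U$ is finite \'etale for a dense open $U\subset X_\kb$. Any local system $\bL$ on $U$ embeds in $g'_\ast g'^\ast\bL$, and (1) follows.

For (2), it suffices to treat $R^if_\ast\Q_p$. The residue field $\kb(T)$ has characteristic zero, so the generic fiber of $f$ has a projective strictly semistable model over a finite extension of $\kb(T)((t))$. The weight spectral sequence \cite{Sai} filters its cohomology by subquotients of the cohomology of the strata of the special fiber. These strata are smooth and projective over a finite extension of $\kb(T)$. We conclude by (1).
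\end{proof}

\begin{lem}\label{lem:descent}
Let $\bL$ be geometrically semisimple and of geometric origin. If $\bL_x$ is motivic for a Zariski dense set of $x\in X(\kb)$, then $\bL$ is motivic.
\end{lem}

\begin{proof}
After enlarging $k$ and shrinking $X$, there is a finite sum $\bM$ of local systems $R^if_\ast\Q_p$ that contains every composition factor of $\bL|_{X_\kb}$. Put $\Lambda=\Hom_{X_\kb}(\bM,\bL)$. By geometric semisimplicity, $\Lambda$ is canonically a direct summand of the local system $\bM^\vee\otimes\bL$. Taking a suitable stalk shows that $\Lambda$ is motivic.

The trace pairing identifies $\Lambda^\vee$ with $\Hom_{X_\kb}(\bL,\bM)$. Coevaluation and evaluation therefore give maps $\bL\to\Lambda\otimes\bM\to\bL$ over $X$. Extend coefficients to $\overline{\Q}_p$ and let $\bL_0$ be a geometric composition factor of $\bL$. On the $\bL_0$-isotypic part, the composite is the multiplicity of $\bL_0$ in $\bM$ divided by $\operatorname{rank}\bL_0$. It is thus invertible, and $\bL$ is a direct summand of the motivic local system $\Lambda\otimes\bM$.
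\end{proof}

\subsection{The obstruction algebra}

Let $H(\bL)$ be the Zariski closure of the image of $\pi_1(X_\kb)$ in the general linear group of a stalk of $\bL$. Its algebraic representations give local systems on $X_\kb$. Those of geometric origin form a Tannakian subcategory stable under subquotients. They are therefore the representations of $H(\bL)/N(\bL)$ for a unique closed normal subgroup $N(\bL)\subset H(\bL)^\circ$. In particular, $\bL$ is of geometric origin if and only if $N(\bL)=1$.

Galois conjugation preserves geometric origin, so $\pi_1(X)$ normalizes both groups. Their Lie algebras $\fn(\bL)\subset\fh(\bL)$ are thus sub-local systems of $\End(\bL)$ on $X$.

\begin{defn}
The \emph{obstruction algebra} of $\bL$ is the local system $\fo(\bL):=[\fh(\bL),\fn(\bL)]$.
\end{defn}

\begin{lem}\label{lem:functorial}\hfill
\begin{enumerate}
\item If $\bL'$ is a subquotient of a tensor construction on $\bL$, then $H(\bL)\to H(\bL')$ maps $N(\bL)$ onto $N(\bL')$. Hence $\fo(\bL')$ is a quotient of $\fo(\bL)$.
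\item If $g\colon Z\to X$ is as in Lemma~\ref{lem:origin}, then $H(g^\ast\bL)$ has finite index in $H(\bL)$, and $N(g^\ast\bL)=N(\bL)$.
\item We have $\fo(\psi\bV)\subset\psi\,\fo(\bV)$.
\end{enumerate}
\end{lem}

\begin{proof}
In (1), the map on monodromy groups is surjective. The image of $N(\bL)$ and the group $N(\bL')$ are normal and act trivially on the same representations, so they are equal.

In (2), the image of $\pi_1(Z_\kb)$ is open in $\pi_1(X_\kb)$. Hence $H(g^\ast\bL)$ is the monodromy group of $\bL$ on a finite \'etale cover of $X_\kb$ through which $g$ factors. By Lemma~\ref{lem:origin}(1), restriction and induction between the two monodromy groups preserve geometric origin. This gives the two inclusions.

In (3), $H(\psi\bV)$ is a subgroup of $H(\bV)$, and restriction of representations corresponds to $\psi$. Lemma~\ref{lem:origin}(2), applied to a faithful representation of $H(\bV)/N(\bV)$, gives $N(\psi\bV)\subset N(\bV)$.
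\end{proof}

\section{The monodromy algebra of a de Rham local system}\label{sec:RH}

\subsection{Review of the $p$-adic Riemann-Hilbert correspondence}

A local system on $X$ with one de Rham stalk is de Rham \cite[Theorem 1.3]{LZ}. Diao, Lan, Liu and Zhu attach to such an $\bL$ an algebraic vector bundle $D(\bL)$ on $X$, with an integrable connection and a filtration satisfying Griffiths transversality \cite[Theorem 1.1]{DLLZ}. The functor $D$ is a tensor functor, commutes with pullback, and agrees with Fontaine's $D_\dR$ on points. In particular it is exact and strict for filtrations. The weights of $\bL$ are at most $1$ if and only if $\Fil^{-1}D(\bL)=D(\bL)$.

We need two further known facts.

\begin{lem}\label{lem:nearby}
If $\bV$ is de Rham, then $\psi\bV$ is de Rham and has the same weights.
\end{lem}

\begin{proof}
Extracting a root of $t$ does not change $\psi\bV$, so we may assume that the monodromy along $t=0$ is unipotent. By \cite[Theorem 1.3]{DLLZ}, $\psi\bV$ is de Rham, and $D(\psi\bV)$ is the restriction to $t=0$ of the filtered logarithmic extension of $D(\bV)$. The graded pieces of this extension are locally free \cite[Theorem 1.7]{DLLZ}.
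\end{proof}

Fix the embedding $B_{\mathrm{st}}\subset B_\dR$ given by $\log p=0$. For $x\in X(\kb)$, the space $D_\pst(\bL_x)$ is then a $\Q_p^{\mathrm{nr}}$-structure on the $\kb$-vector space $D(\bL)_x$.

\begin{thm}[Shimizu]\label{thm:Shimizu}
Let $\bL$ be de Rham. After a finite extension of $k$, any given point of $X(\kb)$ has an affinoid neighborhood $\Delta$ on which $D(\bL)$ has a horizontal basis whose value at every $x\in\Delta(\kb)$ is a basis of $D_\pst(\bL_x)$.
\end{thm}

\begin{proof}
By \cite[Theorem 1.9 and the proof of Theorem 1.1]{Sh22}, $\bL$ is horizontal semistable on such a neighborhood. A basis of its module of horizontal semistable periods is a horizontal basis of $D(\bL)|_\Delta$. Evaluation at $x$ sends the horizontal semistable period ring to that of the point, compatibly with de Rham periods. So the value of this basis at $x$ lies in $D_\pst(\bL_x)$.
\end{proof}

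We call such a $\Delta$, together with its basis, a \emph{period chart}.

\subsection{Subconnections of rank one}

The next proposition rests on the pro-\'etale triviality of line bundles of degree zero, which goes back to Deninger and Werner \cite{DW}.

\begin{prop}\label{prop:line}
Let $\bL$ be de Rham and put $\fh=\fh(\bL)$. Every line subbundle $\ell\subset D(\bL)_\kb$ that is stable under $\nabla$ is stable under $D(\fh)$.
\end{prop}

\begin{proof}
We may assume that $\ell$ is defined over $k$. The map $D(\fh)\otimes\ell\to D(\bL)/\ell$ is horizontal, so it suffices to show that it vanishes at one point. Restricting to a curve with the same monodromy group, we may assume that $X$ is open in a smooth projective curve $C$. We may also replace $(\bL,\ell)$ by $(\bL^{\otimes n},\ell^{\otimes n})$, since a Lie algebra in characteristic zero stabilizes a line if and only if it stabilizes its $n$-th tensor power.

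Give $C$ the log structure defined by $C\setminus X$. The extension $D_{\dR,\log}(\bL)$ of $D(\bL)$ to $C$ has residues with eigenvalues in $\Q\cap[0,1)$ \cite[Theorem 1.7]{DLLZ}. After passing to a tensor power, the saturation $\overline{\ell}$ of $\ell$ in it has residues zero, and hence degree zero. A power of $\overline{\ell}$ extends to a regular model of $C$ with degree zero on each component of the special fiber. Since the residue field of $k$ is finite, a further power is trivial modulo $p^3$. So we may assume that $\overline{\ell}$ has transition functions in $1+p^3\cO^+$.

Let $\widetilde{C}$ be the universal pro-finite Kummer \'etale cover of $C_\kb$. Its Galois group is $\pi=\pi_1(X_\kb)$, and $H^1(\widetilde{C},\Z/p^n)=0$. By the primitive comparison theorem \cite[Theorem 6.2.1]{DLLZ-log}, $H^1(\widetilde{C},\hat{\cO}^+)$ is almost zero and $H^0(\widetilde{C},\hat{\cO})=\mathbb{C}_p$. It follows that $H^0(\widetilde{C},\bB^+_\dR)=B^+_\dR$ and $H^0(\widetilde{C},\bB_\dR)=B_\dR$. The logarithms of the transition functions of $\overline{\ell}$ define a class in $H^1(\widetilde{C},p^2\hat{\cO}^+)$. This class is divisible by $p$, hence zero. Thus $\overline{\ell}\otimes\hat{\cO}$ is trivial on $\widetilde{C}$.

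Consider
\[
\mathcal{M}:=(\overline{\ell}\otimes\OB^+_{\dR,\log})^{\nabla=0}.
\]
Locally $\OB^+_{\dR,\log}$ is a power series ring over $\bB_\dR^+$ \cite[\S2.3]{DLLZ}. As in \cite[Theorem 7.2]{Sch}, $\mathcal{M}$ is therefore an invertible $\bB^+_\dR$-module that lifts $\overline{\ell}\otimes\hat{\cO}$. Since $H^1(\widetilde{C},\hat{\cO})=0$, a generator of $\overline{\ell}\otimes\hat{\cO}$ over $\widetilde{C}$ lifts successively to a generator $s$ of $\mathcal{M}$. So $H^0(\widetilde{C},\mathcal{M})=B_\dR^+s$.

The definition of $D_{\dR,\log}$ and the Poincar\'e lemma \cite[\S2.4]{DLLZ} give a map $\mathcal{M}\to\hat{\bL}\otimes\bB_\dR$. On sections over $\widetilde{C}$ it is a $\pi$-equivariant map $B_\dR^+s\to\bL_x\otimes B_\dR$, where $x$ is the base point and $\pi$ acts trivially on $B_\dR$. The line spanned by the image of $s$ is stable under $\pi$, and hence under $\fh_x$. Over $X$, the comparison isomorphism
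\[
D(\bL)\otimes\OB_\dR\cong\hat{\bL}\otimes\OB_\dR
\]
identifies $\ell\otimes\OB_\dR$ with $\OB_\dR\,s$ and $D(\fh)\otimes\OB_\dR$ with $\hat{\fh}\otimes\OB_\dR$. This proves the proposition.
\end{proof}

\subsection{Formal horizontal bases}

Let $\cF$ be the fraction field of $\kb[[u]]=\kb[[u_1,\ldots,u_q]]$. The common kernel of the derivations $\partial/\partial u_j$ on $\cF$ is $\kb$. The following argument is modeled on the proof of \cite[Theorem A]{BCFN}.

\begin{prop}\label{prop:Ax}
Let $\bP$ be a de Rham local system of rank $n$ on a smooth geometrically connected variety $Z$, and put $\cK=\kb(Z)$ and $\fh=\fh(\bP)$. Fix a basis of $D(\bP)\otimes\cK$, with connection matrix $\Omega$. Assume that this basis becomes horizontal under some $\kb$-embedding $\cK\subset\cF$. Then every element of $D([\fh,\fh])\otimes\cK\subset\mathfrak{gl}_n(\cK)$ is of the form $\Omega(\xi)$ with $\xi\in\Der_\kb\cK$.
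\end{prop}

\begin{proof}
Let $\mathcal{D}$ and $I$ be the kernel and the image of the $\cK$-linear map $\Omega\colon\Der_\kb\cK\to\mathfrak{gl}_n(\cK)$. If $f\in\cK$ is killed by $\mathcal{D}$, then $df$ is a $\cK$-linear combination of the entries of $\Omega$. By assumption these entries pair to zero with each $\partial/\partial u_j$, so $f\in\kb$.

Integrability of the connection says that
\begin{equation}\label{eq:flat}
\xi\bigl(\Omega(\eta)\bigr)-\eta\bigl(\Omega(\xi)\bigr)+[\Omega(\xi),\Omega(\eta)]=\Omega([\xi,\eta]).
\end{equation}
Taking $\xi\in\mathcal{D}$, we see that $I$ is stable under the entrywise action of $\mathcal{D}$. The reduced echelon basis of $I$ is then killed by $\mathcal{D}$, so its entries lie in $\kb$. Thus $I=\fa\otimes_\kb\cK$ for a subspace $\fa\subset\mathfrak{gl}_n(\kb)$. Applying \eqref{eq:flat} with $\Omega(\xi),\Omega(\eta)\in\fa$ shows that $\fa$ is a Lie subalgebra.

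Let $A\subset\mathrm{GL}_n$ be the smallest algebraic subgroup whose Lie algebra contains $\fa$. By Chevalley's theorem, $A$ is the stabilizer of a line in a tensor construction on $\kb^{\,n}$. Since $\Omega$ takes values in $\Lie A$, this line spans a subconnection of the same tensor construction on $D(\bP)$, over a dense open subset of $Z$. Proposition~\ref{prop:line} gives $D(\fh)\otimes\cK\subset\Lie A\otimes\cK$. Finally, $[\Lie A,\Lie A]=[\fa,\fa]\subset\fa$ by \cite[Corollary 7.9]{Bor}.
\end{proof}

\section{Local systems with motivic stalks}\label{sec:stalks}

In this section $\bL$ has rank $\rho$, and $k'/k$ is a finite extension of ramification index at least $d:=\rho^2$. We regard $X(k')$ as a $\Q_p$-analytic manifold. We assume that the set of $x\in X(k')$ with $\bL_x$ motivic does not have measure zero. In particular, $\bL$ is de Rham.

\subsection{A formal family of direct summands}

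Let $u=(u_1,\ldots,u_q)$ be $\Q_p$-analytic coordinates centered at a point of $X(k')$. Taylor expansion of the identity map of $X(k')$ gives a point of $X(k'[[u]])$, which we call the \emph{tautological point}.

\begin{lem}\label{lem:family}
For a suitable center, with tautological point $x$, there exist
\begin{itemize}
\item a smooth $k$-variety $S$, a finite sum $\bM$ of local systems $R^if_\ast\Q_p(j)$ with $f$ smooth and projective over $S$, and a point $y\in S(\kb[[u]])$;
\item horizontal bases $e$ of $x^\ast D(\bL)$ and $e'$ of $y^\ast D(\bM)$ over $\kb[[u]]$;
\item matrices $\iota$ and $r$ over $\Q_p^{\mathrm{nr}}[[u]]$ with $r\iota=1$,
\end{itemize}
such that, in these bases, $\iota\colon x^\ast D(\bL)\to y^\ast D(\bM)$ and $r\colon y^\ast D(\bM)\to x^\ast D(\bL)$ preserve the filtrations.
\end{lem}

The maps $\iota$ and $r$ need not be horizontal.

\begin{proof}
Any finite collection of smooth projective varieties over $\kb$ spreads out over a smooth $\Q$-variety. Hence there is a countable list of pairs $(S,\bM)$ such that every motivic representation is potentially a direct summand of some $\bM_y$ with $y\in S(\kb)$. The spaces $X(\kb)$ and $S(\kb)$ are second countable, so each is covered by countably many period charts.

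Fix a pair $(S,\bM)$, period charts $\Delta$ for $\bL$ and $\Delta'$ for $\bM$, and a finite extension $k''/k'$ over which both charts are defined. Let $k''_0$ be the maximal unramified subfield of $k''$. Let $\Sigma$ be the set of tuples $(x,y,\iota,r)$ with the following properties: $x\in X(k')\cap\Delta(\kb)$ and $y\in\Delta'(k'')$; $\iota$ and $r$ are matrices over $k_0''$ with $r\iota=1$; and in the bases of the charts they define filtered maps between $D(\bL)_x$ and $D(\bM)_y$. This is a closed analytic subset of a second countable $\Q_p$-analytic manifold.

There are countably many such sets $\Sigma$. By functoriality of $D_\pst$, their projections to $X(k')$ cover the set of points with motivic stalk. So for some $\Sigma$ the projection does not have measure zero. Locally $\Sigma$ is the set of $\Q_p$-points of an affinoid space. By noetherian induction, it is a countable union of submanifolds on each of which the projection has constant rank. If all these ranks were less than $q$, the image would have measure zero. Hence the projection has an analytic section on a nonempty open subset of $X(k')$. We take the Taylor expansion of this section, and of the pullbacks of the two bases.
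\end{proof}

\subsection{The bound on Hodge-Tate weights}

\begin{thm}\label{thm:key}
Under the assumptions of this section, all weights of $\fo(\bL)$ are at most $1$.
\end{thm}

\begin{proof}
Take the data of Lemma~\ref{lem:family}. Choose elements $\sigma_1,\ldots,\sigma_d$ of the inertia group of $k$ with distinct restrictions to $k'$. They act on the coefficients of $\kb[[u]]$, commute with the $\partial/\partial u_j$, and fix $\iota$ and $r$. The filtered connections $D(\bL)$ and $D(\bM)$ are defined over $k$. Applying $\sigma_a$ therefore gives points $x_a$, $y_a$ and horizontal bases $e_a$, $e'_a$ for which the \emph{same} matrices $\iota$ and $r$ are filtered maps between $x_a^\ast D(\bL)$ and $y_a^\ast D(\bM)$.

The map $(\sigma_a)_a\colon k'\otimes_{\Q_p}\kb\to\kb^{\,d}$ is surjective. Hence $(x_1,\ldots,x_d)$ is surjective on tangent spaces at $u=0$, and the corresponding $\cF$-point of $X_\kb^d$ lies over the generic point.

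Let $\cK\subset\cF$ be a finitely generated extension of $\kb$ over which all of $x_a$, $y_a$, $e_a$, $e_a'$, $\iota$, $r$ are defined. Choose a smooth variety $Z$ over $\kb$ with function field $\cK$ on which the $x_a$ and $y_a$ are morphisms. Then $Z\to X^d_\kb$ is dominant. Put
\[
\bP:=\bigoplus_{a=1}^d\,(x_a^\ast\bL\oplus y_a^\ast\bM).
\]

We first show that, for each $b$, the sub-local system
\begin{equation}\label{eq:factor}
x_b^\ast\fo(\bL)\subset\End(x_b^\ast\bL)\subset\End(\bP)
\end{equation}
is contained in $[\fh(\bP),\fh(\bP)]$. By dominance, $\fh(\bP)$ surjects onto $\bigoplus_ax_a^\ast\fh(\bL)$. The ideal $\fn(\bP)$ acts trivially on each $y_a^\ast\bM$, and it surjects onto $x_b^\ast\fn(\bL)$ by Lemma~\ref{lem:functorial}(1) and (2). Given $h$ and $n$ in the stalks of $x_b^\ast\fh(\bL)$ and $x_b^\ast\fn(\bL)$, lift $h$ to an element of $\fh(\bP)$ that acts trivially on $x_a^\ast\bL$ for $a\neq b$, and lift $n$ to $\fn(\bP)$. The bracket of the two lifts is $[h,n]$ on $x_b^\ast\bL$ and zero on every other summand. This proves the assertion.

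Next we choose $b$. Let $\Phi_a\subset\mathfrak{gl}_\rho(\cK)$ be the subspace $\Fil^{-1}\End(x_a^\ast D(\bL))$, written in the basis $e_a$. For $0\leq a\leq d$, the $\rho^2+1$ subspaces $\Phi_1\cap\cdots\cap\Phi_a$ form a decreasing chain in $\mathfrak{gl}_\rho(\cK)$, and each contains the identity. So there is $b\leq d$ with
\begin{equation}\label{eq:chain}
\Phi_1\cap\cdots\cap\Phi_{b-1}\subset\Phi_b.
\end{equation}

Let $\Omega_a$ and $\Omega_a'$ be the connection matrices on $Z$ in the bases $e_a$ and $e'_a$. For every $\xi\in\Der_\kb\cK$, Griffiths transversality says that
\[
\nabla_\xi\iota=\xi(\iota)+\Omega'_a(\xi)\iota-\iota\,\Omega_a(\xi)
\]
lies in $\Fil^{-1}\Hom(x_a^\ast D(\bL),y_a^\ast D(\bM))$. Composing with the filtered map $r$, we obtain
\begin{equation}\label{eq:Griffiths}
r\,\xi(\iota)+r\,\Omega'_a(\xi)\iota-\Omega_a(\xi)\in\Phi_a\qquad(1\leq a\leq d).
\end{equation}
The first term does not depend on $a$.

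Now take any $\nu\in D(x_b^\ast\fo(\bL))\otimes\cK$. Proposition~\ref{prop:Ax} applies to $\bP$ and the basis $(e_a,e'_a)_a$. By the assertion about \eqref{eq:factor}, there is a derivation $\xi$ with
\[
\Omega_b(\xi)=\nu,\qquad\Omega_a(\xi)=0\ \ (a\neq b),\qquad\Omega_a'(\xi)=0\ \ (1\leq a\leq d).
\]
For $a<b$, \eqref{eq:Griffiths} gives $r\,\xi(\iota)\in\Phi_a$. Hence $r\,\xi(\iota)\in\Phi_b$ by \eqref{eq:chain}, and then \eqref{eq:Griffiths} for $a=b$ gives $\nu\in\Phi_b$. By strictness, $\Fil^{-1}D(\fo(\bL))=D(\fo(\bL))$.
\end{proof}

\section{The cohomological criterion}\label{sec:criterion}

In the first two subsections, $\dim X\geq1$ and $\bL$ is de Rham. Let $w$ be the difference between its largest and smallest weights, and put $m:=w+1$. We enlarge $k$ freely.

\subsection{An extension with large weights}

Fix $x_0\in X(k)$. Consider the general complete intersection curves of large degree through $x_0$ in a smooth projective compactification of $X$. They give a smooth geometrically connected variety $S$, a smooth projective family of geometrically connected curves $\overline{C}\to S$, an open subset $C\subset\overline{C}$ with a dominant morphism $C\to X$, and a section $o\colon S\to C$ that is contracted to $x_0$. If $X$ is a curve, $S$ is a point and $C=X$. We again write $\bL$ for the pullback to $C$.

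Choose a nonconstant rational function $\lambda$ on the generic fiber of $\overline{C}$ that takes the value $2$ at $o$ and at all points outside $C$. Shrink $S$ so that this holds on each fiber. Let $\mathcal{E}$ be the Legendre elliptic curve with parameter $\lambda$ over $\overline{C}\setminus\lambda^{-1}\{0,1,\infty\}$. Let $\bS$ be the $m$-th symmetric power of its relative $H^1$; the weights of $\bS$ are $0,-1,\ldots,-m$. Put
\[
C^\circ:=C\setminus\lambda^{-1}\{0,1,\infty\},\qquad\bW:=(\bL\otimes\bS)|_{C^\circ},\qquad T:=C^\circ\setminus o(S).
\]
Shrink $S$ further so that $\overline{C}\setminus T$ is finite \'etale over $S$. The restriction $\bW_o=\bL_{x_0}\otimes\bS_o$ to the section $o$ is geometrically constant. We write $j_\ast$ for the underived direct image from an open curve to its smooth compactification.

Let $z\in T(\kb)$ lie over $s\in S(\kb)$. Put $\pi=\pi_1(T_s,z)$ and let $\pi'\subset\pi$ be the kernel of the action on $\bL_z$. The action of $\pi$ on $H^1(\mathcal{E}_z)$ has Zariski dense image in $\mathrm{SL}_2$. The normal subgroup $\pi'$ contains the loops around the zeros of $\lambda$, and these act with infinite order. So $\pi'$ also has Zariski dense image. Hence every subgroup of finite index in $\pi'$ acts absolutely irreducibly and nontrivially on $\bS_z$. In particular,
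\begin{equation}\label{eq:vanishing}
H^0(\overline{C}_s,j_\ast\bW)=H^2(\overline{C}_s,j_\ast\bW)=0.
\end{equation}

The relative cohomology groups
\[
\bE_z:=H^1(\overline{C}_s\setminus\{o\},\{z\};j_\ast\bW)
\]
form a local system $\bE$ on $T$. By \eqref{eq:vanishing}, the boundary map $\partial\colon\bW\to\bE$ is injective and the residue map $\res\colon\bE\to\bW_o(-1)$ is surjective. We have $\res\circ\,\partial=0$.

\begin{prop}\label{prop:extension}
If $\bL$ is not of geometric origin, then $\fo(\bE)$ has a weight at least $2$.
\end{prop}

\begin{proof}
The map $\phi\mapsto\partial\circ\phi\circ\res$ embeds the local system
\[
\Hom(\bW_o(-1),\bW)=\Hom(\bL_{x_0},\bL)\otimes\Hom(\bS_o,\bS)(1)
\]
into $\End(\bE)$. The group $H(\bE)$ acts on it through its action on $\bW$ alone. In computations with geometric monodromy we fix a generator of $\hat{\Z}(1)$ and omit the twist.

We regard $\bE_z$ as a subspace of $H^1(T_s,\{z\};\bW)$, which is the space of continuous cocycles $c\colon\pi\to\bW_z$. Then $\partial v$ is the coboundary $\delta\mapsto\delta v-v$. An element $\gamma\in\pi$ sends $c$ to the cocycle $\delta\mapsto\gamma\,c(\gamma^{-1}\delta\gamma)$, which equals $c+\partial(c(\gamma))$. Let $\epsilon$ be a path in $T_s$ from a tangential base point at $o$ to $z$. It induces an isomorphism $\epsilon_\bL\otimes\epsilon_\bS\colon\bW_o\to\bW_z$. The corresponding loop $\gamma_\epsilon$ around $o$ satisfies $c(\gamma_\epsilon)=(\epsilon_\bL\otimes\epsilon_\bS)(\res c)$. So $\gamma_\epsilon$ acts on $\bE_z$ by the unipotent operator
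\[
1+\partial\circ(\epsilon_\bL\otimes\epsilon_\bS)\circ\res,
\]
and $\epsilon_\bL\otimes\epsilon_\bS$ lies in $\fh(\bE)_z$. Composing $\epsilon$ with elements of $\pi'$ and using Burnside's theorem, we obtain
\[
\epsilon_\bL\otimes\Hom(\bS_o,\bS_z)\subset\fh(\bE)_z.
\]

By Lemma~\ref{lem:origin}(1) we have $N(\bL|_T)\neq1$, whereas $N(\bS)=1$. Apply Lemma~\ref{lem:functorial}(1) to the three summands of $\bE\oplus\bL\oplus\bS$. It gives $g\in N(\bE)(\overline{\Q}_p)$ that acts on $\bW_z$ as $g_\bL\otimes1$ with $g_\bL\neq1$. Put $\phi=(g_\bL-1)\epsilon_\bL\neq0$. Since $N(\bE)$ is normal, $\Ad(g)-1$ maps $\fh(\bE)$ into $\fn(\bE)$. Therefore
\begin{equation}\label{eq:block}
\phi\otimes\Hom(\bS_o,\bS_z)\subset\fn(\bE)_z\otimes\overline{\Q}_p.
\end{equation}
The identity component $H(\bE)^\circ$ acts trivially on $\fn(\bE)/\fo(\bE)$. It contains the image of a subgroup of finite index in $\pi'$, and that subgroup has no coinvariants on the left side of \eqref{eq:block}. So the left side lies in $\fo(\bE)_z\otimes\overline{\Q}_p$.

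Let $Q\subset\Hom(\bL_{x_0},\bL_z)$ be the space of all $\phi'$ with $\phi'\otimes\Hom(\bS_o,\bS_z)(1)\subset\fo(\bE)_z$. It is stable under the arithmetic fundamental group of $T$, and we have just seen that it is nonzero. Its weights are at least $-w$. Since $\Hom(\bS_o,\bS)(1)$ has the weight $m+1=w+2$, the sub-local system $Q\otimes\Hom(\bS_o,\bS)(1)$ of $\fo(\bE)$ has a weight at least $2$.
\end{proof}

\subsection{A degeneration of double covers}

We will use the decomposition theorem in the following form \cite[6.2.5, 6.2.10]{BBD}. Let $f\colon Y\to Z$ be a projective morphism from a smooth variety to an irreducible one. Then the intersection complex on $Z$ of the generic local system $R^if_\ast\Q_p$ is, up to shift, a direct summand of $Rf_\ast\Q_p$. This is compatible with the Galois action, since the splitting attached to a relatively ample class \cite{Del} and the decomposition by supports are canonical.

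Put $\kappa=k(T)$. The curve $\overline{C}_\kappa$ has two distinct rational points, namely $o$ and the tautological point $z$. Choose a line bundle $\mathcal{A}$ on $\overline{C}_\kappa$, a section $\alpha$ of $\mathcal{A}$ whose divisor $\Gamma$ is reduced and satisfies $\{o,z\}\subset\Gamma\subset C^\circ_\kappa$, and a section $\beta$ of $\mathcal{A}^{\otimes2}$ with no zero on $\Gamma$. The equation
\[
v^2=\alpha^2+t\beta
\]
defines a family of double covers of $\overline{C}_\kappa$ with parameter $t$. It is semistable at $t=0$, where the fiber consists of two copies $v=\pm\alpha$ of $\overline{C}_\kappa$ crossing over $\Gamma$.

Spreading out, we get double covers $\varpi\colon C'_b\to\overline{C}_s$ for $b$ in a dense open subset $B\subset T\times\mathbb{G}_m$, where $s$ is the image of $b$ in $S$. After shrinking $B$, each $C'_b$ is smooth and connected, $\varpi$ is \'etale over $\overline{C}_s\setminus C_s^\circ$, and the groups
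\[
\bV_b:=H^1(C'_b,\varpi^\ast j_\ast\bW)^-
\]
form a local system $\bV$ on $B$. The superscript denotes the anti-invariants of the covering involution.

\begin{prop}\label{prop:test}\hfill
\begin{enumerate}
\item For $b\in B(\kb)$, the representation $\bV_b$ is a direct summand of $IH^{m+1}(Z_b,\bL)$ for some smooth connected projective variety $Z_b$ with a surjective morphism to $\overline{C}_s$.
\item On a dense open subset of $T$, the local system $\bE$ is a subquotient of $\psi\bV$.
\item If $\fo(\bV)$ is de Rham with weights at most $1$, then $\bL$ is of geometric origin.
\end{enumerate}
\end{prop}

\begin{proof}
For (1), pull back $\mathcal{E}$ to $C_b'$, and let $f\colon Z_b\to C'_b$ be a smooth projective compactification of its $m$-fold fiber power. The morphism $f$ is smooth over the points where $\bL$ is not defined, because $\lambda=2$ there. So the intersection complex of $\bL$ on $Z_b$ is a shift of $f^\ast j_\ast\bL$, and
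\[
IH^{m+1}(Z_b,\bL)=H^{m+1}(C'_b,j_\ast\bL\otimes Rf_\ast\Q_p).
\]
The complex $j_\ast\bS[-m]$ is a direct summand of $Rf_\ast\Q_p$. The singular points of $\bL$ and $\bS$ are disjoint and $\varpi$ is \'etale over them, so $j_\ast\bL\otimes j_\ast\bS=\varpi^\ast j_\ast\bW$ on $C_b'$. This proves (1).

For (2), let $R\Psi$ denote nearby cycles at $t=0$, and consider the perverse sheaf
\[
\cP:=(\varpi_\ast R\Psi\Q_p)^-[1]
\]
on $\overline{C}_\kappa$. The sheaf $j_\ast\bW$ is lisse near $\Gamma$, and away from $\Gamma$ the family is \'etale over a constant one near $t=0$. Proper base change therefore identifies the generic stalk of $\psi\bV$ with $H^0(\overline{C}_{\overline{\kappa}},j_\ast\bW\otimes\cP)$.

Let $i$ be the inclusion of $\overline{C}_\kappa\setminus\Gamma$, so that $i^\ast\cP=\Q_p[1]$. The anti-invariant part of the direct image of the constant sheaf on the special fiber is $i_!\Q_p$. The vanishing cycles form a skyscraper of rank one at each node, on which the involution acts by $-1$. Thus $i_!\Q_p[1]$ is a perverse subsheaf of $\cP$, with quotient of length one at each point of $\Gamma$. Dually, $Ri_\ast\Q_p[1]$ is a quotient of $\cP$. Take the kernel of the map from $\cP$ to the vanishing cycles at $\Gamma\setminus\{o\}$, and divide it by the skyscraper subobjects of $i_!\Q_p[1]$ at $\Gamma\setminus\{z\}$. We obtain a subquotient $\cP'$ of $\cP$ that equals $i_!\Q_p[1]$ near $z$, $Ri_\ast\Q_p[1]$ near $o$, and $\Q_p[1]$ elsewhere.

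The composition factors of $\cP$ are $\Q_p[1]$ and skyscrapers on $\Gamma$. By \eqref{eq:vanishing}, their tensor products with $j_\ast\bW$ have cohomology only in degree zero. So the functor $H^0(\overline{C}_{\overline{\kappa}},j_\ast\bW\otimes-)$ is exact on subquotients of $\cP$. It sends $\cP'$ to the generic stalk of $\bE$, which proves (2).

In the situation of (3), the weights of $\psi\,\fo(\bV)$ are at most $1$ by Lemma~\ref{lem:nearby}. By (2) and Lemma~\ref{lem:functorial}, $\fo(\bE)$ is generically a subquotient of $\psi\,\fo(\bV)$. We conclude by Proposition~\ref{prop:extension}.
\end{proof}

\subsection{Proof of the criterion}

\begin{thm}\label{thm:main}
Let $\bL$ be a local system on $X$. If $\bL$ is motivic, then it satisfies condition (2) of Theorem~\ref{intro:main}. Conversely, if $\bL$ satisfies that condition, then it is of geometric origin. If it is also geometrically semisimple, then it is motivic.
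\end{thm}

\begin{proof}
For the first assertion we may assume that $\bL|_U=R^if_\ast\Q_p$ with $f\colon Y\to U$ smooth and projective. Given $Z$, choose a smooth dense open $Z^\circ\subset Z$ that maps to $U$, and a smooth projective compactification $Y'$ of $Y\times_UZ^\circ$ that maps to $Z$. By the decomposition theorem, $IH^a(Z,\bL)$ is a direct summand of $H^{a+i}(Y',\Q_p)$.

Conversely, assume condition (2). Taking $Z$ to be a point shows that all stalks over $U$ are motivic. In particular $\bL$ is de Rham, and we may assume $\dim X\geq1$. For $b$ in a dense open subset of $B$, the image of $C_s$ meets $U$, and so $\bV_b$ is motivic by Proposition~\ref{prop:test}(1). By Theorem~\ref{thm:key}, applied over any sufficiently ramified field, $\fo(\bV)$ is de Rham with weights at most $1$. Proposition~\ref{prop:test}(3) shows that $\bL$ is of geometric origin. The last assertion follows from Lemma~\ref{lem:descent}.
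\end{proof}

\begin{rem}
The proof uses condition (2) only for points and for the varieties $Z_b$, which are smooth of dimension $w+2$. If $X$ is projective, then $Z_b\to X$ is a morphism, and its intersection cohomology is ordinary cohomology.
\end{rem}

\section{Applications and related topics}\label{sec:applications}

We first prove the criterion in terms of stalks. An ideal of $\fh(\bL)$ means a sub-local system that is an ideal.

\begin{thm}\label{thm:stalks}
Assume that $\fh(\bL)$ is semisimple and has no nonzero ideal with all weights in $\{-1,0,1\}$. Let $k'/k$ have ramification index at least $(\operatorname{rank}\bL)^2$, and assume that the set of $x\in X(k')$ with $\bL_x$ motivic does not have measure zero. Then $\fh(\bL)$ is of geometric origin. If $H(\bL)^\circ$ is adjoint, then $\bL$ is motivic.
\end{thm}

\begin{proof}
Since $\fh(\bL)$ is semisimple, $\fo(\bL)=\fn(\bL)$. Its weights are integers, at most $1$ by Theorem~\ref{thm:key}. The Killing form makes $\fn(\bL)$ self-dual, so they lie in $\{-1,0,1\}$. Hence $\fn(\bL)=0$. Thus $N(\bL)$ is a finite normal subgroup of $H(\bL)^\circ$, and it is therefore central. This proves the first assertion. In the adjoint case $N(\bL)=1$. A subset of $X(k')$ that does not have measure zero is Zariski dense, so Lemma~\ref{lem:descent} applies.
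\end{proof}

\begin{example}\label{ex:Mumford}
The assumption on weights cannot be dropped. Let $X$ be a split Mumford curve of genus at least two. The profinite completion of its Schottky group is a quotient of $\pi_1(X)$ onto which $\pi_1(X_\kb)$ surjects. Homomorphisms from this quotient onto open subgroups of $\mathrm{PGL}_2(\Z_p)$, followed by the adjoint representation, give uncountably many geometrically non-isomorphic local systems. All of their stalks are trivial Galois representations. Only countably many of them are of geometric origin. Indeed, after choosing $\kb\cong\mathbb{C}$, such a local system has algebraic traces on the topological fundamental group, and finitely many traces determine it. By Theorem~\ref{thm:main}, each of the others has a cohomology group $H^i(Z,\bL)$ that is not motivic.
\end{example}

We end with local systems over number fields. Geometric origin over $\overline{\Q}$ is defined as in Section~\ref{sec:origin}. For an arithmetic local system, it is the geometric part of the conclusion of the conjecture of Liu and Zhu.

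\begin{cor}\label{cor:global}
Let $X$ be a smooth geometrically connected variety of positive dimension over a number field $F$. Let $\bL$ be a local system on $X$ that is absolutely irreducible on $X_{\overline{F}}$ and de Rham at a place $v\mid p$. Construct $B$ and $\bV$ as in Section~\ref{sec:criterion} over a finite extension $k$ of $F_v$, and let $k'/k$ have ramification index at least $(\operatorname{rank}\bV)^4$. Then for every $b\in B(k')$ outside a set of measure zero, the following conditions are equivalent:
\begin{enumerate}
\item $\bL|_{X_{\overline{F}}}$ is of geometric origin.
\item The Galois representation $\End(\bV_b)$ of $k'$ is motivic.
\end{enumerate}
\end{cor}

\begin{proof}
Geometric origin over $\overline{F}$ is equivalent to geometric origin over $\kb$, by spreading out a family over a finitely generated $\overline{F}$-algebra and specializing.

Assume (1). On a dense open subset, choose $\bM=R^if_\ast\Q_p$ with $\Lambda:=\Hom_{X_\kb}(\bL,\bM)\neq0$. Then $\bL\otimes\Lambda$ is a geometric isotypic component of $\bM$, so it is motivic. By Theorem~\ref{thm:main} and Proposition~\ref{prop:test}(1), $\bV_b\otimes\Lambda$ is motivic for $b$ outside a proper closed subset of $B$. The same then holds for the direct summand $\End(\bV_b)$ of $\End(\bV_b\otimes\Lambda)$.

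Assume instead that (2) holds on a set that does not have measure zero. By Theorem~\ref{thm:key}, $\fo(\End\bV)$ is de Rham with weights at most $1$. The kernel of the surjection $\fo(\bV)\to\fo(\End\bV)$ consists of scalars of trace zero, so it vanishes. Proposition~\ref{prop:test}(3) now gives (1). Thus (2) holds almost everywhere if (1) is true, and almost nowhere if (1) is false.
\end{proof}

\end{document}
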